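\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathbb O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
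\newcommand{\fh}{\mathfrak h}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Primitive and highly transitive linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the infinite linear groups that admit a faithful primitive action, removing the hypotheses ``countable'' and ``non-torsion'' from a theorem of Gelander and Glasner. We also classify those that admit a faithful highly transitive action: they are exactly the non-torsion ones that satisfy no mixed identity. Both results hold over every field and in every cardinality. In particular $\PSL_n(\Z)$ is highly transitive for all $n\ge2$, and every linear group that is not virtually solvable has a maximal subgroup of infinite index.
\end{abstract}

\maketitle

\section{Introduction}

A group of matrices comes with an action on a vector space, but this reveals little about its actions on sets. Margulis and So\u{\i}fer discovered that the dynamics behind the Tits alternative can be turned into a source of permutation representations. Gelander and Glasner developed this idea into a criterion for a countable linear group with an element of infinite order to be primitive. Here we complete their classification, and we solve the same problem for the much stronger property of high transitivity.

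\subsection{Terminology}
A \emph{linear group} is a subgroup of $\GL_n(K)$, for any field $K$. A group is \emph{primitive} if it has a proper maximal subgroup with trivial core. It is \emph{quasiprimitive} if it acts faithfully on a set so that every non-trivial normal subgroup is transitive. It is \emph{highly transitive} if it acts faithfully on an infinite set, transitively on $m$-tuples of distinct points for every $m$. High transitivity implies primitivity, which implies quasiprimitivity.

A \emph{mixed identity} of $\Gamma$ is a non-trivial element of a free product $\Gamma*F_r$ that is killed by every substitution of elements of $\Gamma$ for the variables.

Following \cite{GG}, let $\Gamma=\Delta\ltimes M$, where $\Delta\le\Aut(M)$ leaves no proper non-trivial subgroup of $M$ invariant. Then $\Gamma$ is of \emph{affine type} if $M$ is a vector space over a prime field, and of \emph{diagonal type} if $M$ is non-abelian and $\Delta$ contains its inner automorphisms.

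\begin{definition}\label{def:lin}
A group $\Gamma$ satisfies the \emph{linear conditions for primitivity} if it embeds in $\Aut(G)$, for an adjoint semisimple group $G\ne1$ over an algebraically closed field $K$, so that $\Gamma^\circ=\Gamma\cap G$ is Zariski dense in $G$ and $\Gamma$ permutes the simple factors of $G$ transitively.
\end{definition}

Here $\Aut(G)$ is the group of algebraic automorphisms, and $G$ is its identity component. For infinite groups this is a rewording of the definition in \cite{GG}.

\subsection{The Gelander--Glasner theorem}
Margulis and So\u{\i}fer \cite{MS} proved that a finitely generated linear group has a maximal subgroup of infinite index unless it is virtually solvable. For faithful actions there is the following result.

\begin{theorem}[Gelander and Glasner \cite{GG}]\label{thm:GG}
An infinite countable linear group that is not a torsion group is primitive if and only if it satisfies the linear conditions for primitivity, or is of affine or diagonal type.
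\end{theorem}

Both hypotheses remain in the later accounts \cite{GG2,GGS}, where uncountably many primitive actions are produced in the first case.

High transitivity has been established under assumptions of rank one flavor. Hull and Osin \cite{HO} proved it for countable acylindrically hyperbolic groups with no non-trivial finite normal subgroup. Gelander, Glasner and So\u{\i}fer \cite{GGS} proved it for countable, unbounded, center-free, Zariski dense subgroups of $\SL_2$ over a local field. Hull and Osin also found an obstruction: a countable highly transitive group either contains the finitary alternating group or has no mixed identity. For groups with a faithful minimal action of general type on a tree, the absence of mixed identities is also sufficient \cite{FLMS}.

Much less is known in higher rank. Gelander and Meiri \cite{GM} constructed primitive actions of $\SL_n(\Z)$, $n\geq 3$, that are \emph{not} $2$-transitive. We know of no earlier construction of a faithful $2$-transitive action of $\PSL_3(\Z)$.

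\subsection{Statements of the main results}

\begin{theorem}\label{thm:prim}
For an infinite linear group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is primitive.
\item $\Gamma$ is quasiprimitive.
\item $\Gamma$ satisfies the linear conditions for primitivity, or is of affine or diagonal type.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:MS}
A linear group that is not virtually solvable has a maximal subgroup of infinite index. In any linear group, the intersection of all such subgroups is virtually solvable.
\end{corollary}

\begin{definition}\label{def:ht}
A group $\Gamma$ satisfies the \emph{linear conditions for high transitivity} if, in addition to the conditions of Definition \ref{def:lin}, there is a conjugacy class $\mathcal P$ of proper parabolic subgroups of $G$ such that every $1\ne c\in\Gamma$ maps some $P\in\mathcal P$ to a parabolic subgroup opposite to $P$.
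\end{definition}

\begin{theorem}\label{thm:ht}
For an infinite linear group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is highly transitive.
\item $\Gamma$ is not a torsion group and has no mixed identity.
\item $\Gamma$ is not a torsion group and satisfies the linear conditions for high transitivity.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ex}
Let $\Gamma$ be a non-torsion Zariski dense subgroup of an adjoint simple algebraic group $H$. If $H$ is of type $A$, $D$ or $E$, or if $\Gamma$ is torsion free, then $\Gamma$ is highly transitive. This applies to $\PSL_n(\Z)$ and $\PSL_n(\C)$ for $n\ge2$, and to $\SO_3(\R)$.
\end{corollary}

\begin{remark}
Neither condition in (2) can be dropped. The torsion group $\PSL_2(\overline{\mathbb F}_p)$ has no mixed identity \cite{To}. The group $\PSp_{2n}(\Z)$, $n\ge2$, has one: if $u$ is a transvection and $s\ne\pm1$ is an involution in $\mathrm{Sp}_{2n}(\Z)$, then $sv\perp v$ for every vector $v$, so $x^{-1}ux$ commutes with $sx^{-1}uxs$ for every $x$. Thus $\PSp_{2n}(\Z)$ is not highly transitive, although its torsion free subgroups of finite index are.
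\end{remark}

\subsection{Methods}
We build a point stabilizer by the inductive scheme of Hull and Osin \cite{HO}, in which each step joins two prescribed tuples of cosets. In higher rank there are two difficulties.

The first is algebraic. Ping-pong needs one flag variety on which $\Gamma$ has proximal elements, and on which every non-trivial element moves some flag to an opposite one. The relevance of the latter property to mixed identities was discovered by Tomanov \cite{To}; see also \cite{Go,AG}. We show that such a flag variety exists whenever $\Gamma$ is non-torsion and has no mixed identity. The proof uses the opposition diagrams of Parkinson and Van Maldeghem \cite{PV}.

The second is dynamical. Repelling sets are neighborhoods of hyperplanes, and those of the subgroup already built might fill the whole space. We prevent this by keeping a Poincar\'e series convergent at a small exponent.

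For uncountable groups we replace proximal elements by algebraically generic ones. For torsion groups we use the structure theory of Larsen and Pink \cite{LP}.

\subsection{How to read this paper}
Section \ref{sec:strategy} reduces the constructions to a single extension step. Section \ref{sec:nec} proves the necessary conditions for high transitivity. Sections \ref{sec:count}, \ref{sec:uncount} and \ref{sec:torsion} treat countable, uncountable and torsion groups, and Section \ref{sec:proofs} assembles the results. A reader interested only in $\PSL_n(\Z)$ needs just Proposition \ref{prop:ext} and \S\S\ref{ss:step1}--\ref{ss:step2}. There one may take $V=\mathfrak{sl}_n(\C)$ with the trace form, and $X$ the set of lines spanned by nilpotent matrices of rank one.

\section{A strategy for constructing point stabilizers}\label{sec:strategy}

We begin with a lemma from \cite[\S7.1]{GG}, and recall its proof to show that countability is not needed.

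\begin{lemma}\label{lem:lin}
Let $\Gamma$ be an infinite linear group with no non-trivial finite normal subgroup, in which no two non-trivial normal subgroups commute. Then $\Gamma$ satisfies the linear conditions for primitivity. Conversely, under these conditions the Zariski closure of every non-trivial normal subgroup contains $G$, and any two such subgroups intersect non-trivially.
\end{lemma}

\begin{proof}
The group $\Gamma$ meets the radical of its Zariski closure trivially. It acts with finite, hence trivial, kernel on the adjoint semisimple quotient of the identity component. Group the simple factors into $\Gamma$-orbits. The kernels of the actions on the resulting products have trivial intersection, so one of them is trivial.

For the converse let $1\ne N\lhd\Gamma$. Then $[\overline N,G]\le\overline N$ is a non-trivial connected $\Gamma$-invariant normal subgroup of $G$, so it equals $G$. Two such subgroups $N$ therefore cannot commute.
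\end{proof}

A subgroup $\Delta\le\Gamma$ is \emph{prodense} if $\Delta N=\Gamma$ for all $1\ne N\lhd\Gamma$. The criterion for primitivity that we use is from \cite{GG}:
\begin{equation}\label{eq:crit}
\parbox{0.8\textwidth}{if $\Delta\neq\Gamma$ is prodense and $\la\Delta,F\ra=\Gamma$ for a finite set $F$, then $\Gamma$ is primitive.}
\end{equation}
Indeed, a subgroup that is maximal among those containing $\Delta$ but not $F$ is a maximal subgroup. It is prodense, so its core is trivial.

For high transitivity, call a subset of $\Gamma$ \emph{small} if its cardinality is less than $|\Gamma|$. Given a subgroup $\Delta$ and letters $\tau_1,\dots,\tau_m$, a \emph{reduced word} is an expression
\begin{equation}\label{eq:word}
d_0\sigma_1d_1\cdots\sigma_kd_k,\qquad k\ge1,\quad d_j\in\Delta,\quad \sigma_j\in\{\tau_1^{\pm1},\dots,\tau_m^{\pm1}\},
\end{equation}
with $d_j\ne1$ whenever $\sigma_{j+1}=\sigma_j^{-1}$. A tuple $(a_1,\dots,a_m)$ in $\Gamma$ is \emph{$\Delta$-separated} if the cosets $a_i\Delta$ are distinct.

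\begin{proposition}\label{prop:ext}
Let $\Gamma$ be an infinite group and $\cT$ a family of subgroups containing the trivial one. If $\Gamma$ is uncountable, assume that $\cT$ consists of all small subgroups. Suppose the following holds.
\begin{itemize}
\item[(E)] For every $\Delta\in\cT$, every small $E\subset\Gamma$ and all $\Delta$-separated $m$-tuples $(a_i)$, $(b_i)$, there is $t\in\Gamma$ such that, for $\tau_i=b_i^{-1}ta_i$, the group $\la\Delta,\tau_1,\dots,\tau_m\ra$ is in $\cT$ and no reduced word takes a value in $E$.
\end{itemize}
Then $\Gamma$ is highly transitive.
\end{proposition}

\begin{proof}
Applying (E) with $m=1$, $a_1=b_1=1$ and $E=\{1\}$ gives $\la\Delta,t\ra=\Delta*\la t\ra$. So every $c\ne1$ has a conjugate outside any given $\Delta\in\cT$.

Enumerate, by the ordinals $j<|\Gamma|$, the triples consisting of an element $c\ne1$ and two tuples of equal length. We construct increasing subgroups $\Delta_j\in\cT$ and small sets $E_j$ disjoint from them, starting from $\Delta_0=1$ and $E_0=\emptyset$. At stage $j$, form $E_{j+1}$ by adding to $E_j$ a conjugate of $c$ outside $\Delta_j$. If both tuples are $\Delta_j$-separated, apply (E) with $E_{j+1}$ and put $\Delta_{j+1}=\la\Delta_j,\tau_1,\dots,\tau_m\ra$. Otherwise put $\Delta_{j+1}=\Delta_j$. At limit stages take unions. These stages occur only for uncountable $\Gamma$, and the sets stay small because they have cardinality at most $|j|+\aleph_0$.

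Let $\Delta=\bigcup\Delta_j$. It misses $\bigcup E_j$, so the action on $\Gamma/\Delta$ is faithful, and $\Gamma/\Delta$ is infinite. Two $\Delta$-separated tuples were separated at the stage when they were considered. The element $t$ of that stage satisfies $ta_i\Delta=b_i\Delta$ for all $i$.
\end{proof}

\section{Mixed identities and opposition}\label{sec:nec}

The aim of this section is the following implication.

\begin{theorem}\label{thm:nec}
An infinite linear group with no mixed identity satisfies the linear conditions for high transitivity.
\end{theorem}

\subsection{Generalities on opposition diagrams}
Let $G$ be adjoint and semisimple. Fix a maximal torus $T$ and a Borel subgroup $B=TU$. Let $\Pi$ be the set of simple roots and $\iota=-w_0$ the opposition involution. The \emph{type} of a parabolic subgroup is the set of simple roots that are not roots of its Levi factor. The group $\Aut(G)$ acts on $\Pi$ through $\Aut(G)/G$. It is the disjoint union of the cells $BwB$, where $w$ ranges over $N_{\Aut(G)}(T)/T$.

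For $c\in\Aut(G)$ let $\cC$ be its $G$-conjugacy class, and let $w_c$ be the element whose cell meets $\cC$ in a dense open subset. Put
$$J(c)=\{\alpha\in\Pi: w_c\alpha>0\},\qquad D(c)=\Pi\setminus J(c).$$
The next lemma is essentially known; compare \cite{CLT,PV}.

\begin{lemma}\label{lem:cell}
Let $w=w_c$ and $J=J(c)$.
\begin{enumerate}
\item[(a)] $w\alpha=\alpha$ for all $\alpha\in J$.
\item[(b)] $D(\gamma c\gamma^{-1})=\gamma D(c)$ for $\gamma\in\Aut(G)$, and $\iota D(c)=D(c)$.
\item[(c)] If $c$ maps some parabolic subgroup of type $I$ to an opposite one, then $I\subset D(c)$. The converse holds if $I$ is invariant under $\iota$ and $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $s=s_\alpha$, and assume that $c\in BwB$. For generic $p\in BsB$ the element $p^{-1}cp$ is still in $BwB$. Since $ws$ is longer than $w$, it also lies in $BwsB\cup BswsB$. Hence $sws=w$, and $w\alpha=\alpha$.

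(b) The first claim is transport of structure. In particular $J$ is invariant under the diagram automorphism $\tau$ induced by $c$. Let $w_J$ be the longest element in the Weyl group of $J$. By (a), $\rho=-w_Jw$ preserves the positive roots and preserves $J$. So it is a diagram automorphism, necessarily $\iota\tau$. Thus $\iota J=J$.

(c) Let $P\supset B$ have type $I$. The automorphisms mapping $P$ to an opposite of $P$ form an open $B$-bi-invariant set. It meets $\cC$ if and only if it contains $BwB$. In that case $w$ sends the roots in $I$ to negative roots. Conversely, let $I\subset D(c)$ be invariant, and let $\lambda$ be the sum of the fundamental weights in $I$. Then $w\lambda=-w_J\rho\lambda=-\lambda$, so $wPw^{-1}$ is opposite to $P$.
\end{proof}

For $\Gamma$ as in Definition \ref{def:lin} put
$$D_\Gamma=\bigcap_{1\ne c\in\Gamma}D(c).$$
This set is invariant under $\iota$ and $\Gamma$. By Lemma \ref{lem:cell}(c), the linear conditions for high transitivity say exactly that $D_\Gamma\ne\emptyset$.

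Until \S\ref{ss:necc} we work with an adjoint \emph{simple} group $H$. By Lemma \ref{lem:cell}(c), $D(c)$ is the set of encircled nodes in the opposition diagram of $c$, acting on the building of $H$. These diagrams are classified in \cite{PV}. We need the following extract from the tables there, in Bourbaki's labelling.

\begin{theorem}[Parkinson and Van Maldeghem]\label{thm:PV}
Let $1\ne c\in\Aut(H)$.
\begin{enumerate}
\item[(a)] In types $A_1,A_2,E_7,E_8$ there is a node common to all $D(c)$. In the remaining types other than $D_4$, either $a\in D(c)$ or $D(c)=b$, where $a$ and $b$ are as follows.
$$\begin{array}{c|ccccc}
 &A_n&B_n,C_n,D_n&E_6&F_4&G_2\\ \hline
a&2&2&2&1&1\\
b&\{1,n\}&\{1\}&\{1,6\}&\{4\}&\{2\}
\end{array}$$
\item[(b)] In type $D_4$, up to a diagram automorphism, $D(c)$ is one of: $\Pi$; a single node; $\{1,2\}$, with $c\in H$; $\{1,3,4\}$, with $c$ of order $3$ modulo $H$.
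\item[(c)] In types $A,D,E$, if $c\in H$ then $D(c)$ contains the simple roots that are not orthogonal to the highest root.
\end{enumerate}
\end{theorem}

The following lemma is a form of the local structure theorem \cite{BLV}. We prove it directly, since we need it in every characteristic. Write $\fh=\mathrm{Lie}(H)$. Note that each element of $\cC\cap Bw_cB$ is $U$-conjugate to a product $nu$, where $n$ represents $w_c$ and $u\in U$.

\begin{lemma}\label{lem:key}
Let $nu\in\cC$ be such a product, and let $\alpha\in J(c)$. Then $n$ acts trivially on the root space $\fh_\alpha$, and both $n$ and $u$ commute with the torus $\alpha^\vee(K^\times)$.
\end{lemma}

\begin{proof}
Put $w=w_c$. Since $w\alpha=\alpha$, the element $n$ commutes with $\alpha^\vee(K^\times)$ and normalizes $L=\la T,U_{\pm\alpha}\ra$. It acts on $L/Z(L)=\PGL_2(K)$ as conjugation by some diagonal element $t$. Write $u=u_\alpha r$, with $u_\alpha\in U_\alpha$ and $r$ in the unipotent radical of $LB$. For $l\in L$,
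$$l^{-1}nul=n\cdot(n^{-1}l^{-1}nu_\alpha l)\cdot(l^{-1}rl).$$
The class $\cC$ lies in the closure of $BwB$, so it misses $Bws_\alpha B$. Hence the middle factor is in $B$ for every $l$. In $\PGL_2(K)$ this says that all conjugates of $tu_\alpha$ are upper triangular. So $t=1$ and $u_\alpha=1$. In particular $n$ is trivial on $\fh_\alpha$.

Define a regular function $\chi$ on $BwB=U(wT)U$ as the scalar by which the middle component acts on $\fh_\alpha$. We have shown that $\chi=1$ on $\cC\cap BwB$. Let $\ell\in\fh^*$ be equal to $d\alpha$ on $\mathrm{Lie}(T)$ and zero on the root spaces. After left translation, the differential of $\chi$ at $n$ is the restriction of $\ell$. Differentiating $\chi(x^{-1}nuxu^{-1})=1$ at $x=1$ gives
$$\ell(\Ad(u)Y)=\ell(\Ad(n^{-1})Y)=\ell(Y)\qquad(Y\in\fh).$$
So $u$ fixes $\ell$.

Write $u=u_1u_0$, where $u_0$ is a product of root elements for roots orthogonal to $\alpha$, and $u_1$ is a product of root elements for the other positive roots. Then $u_0$ commutes with $\alpha^\vee(K^\times)$ and fixes $\ell$, so $u_1$ fixes $\ell$. Suppose that $u_1\ne1$. Let $\beta$ be a root of least height whose coordinate $y$ in $u_1$ is non-zero. Then $\beta\ne\alpha$, and
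$$0=\ell(e_{-\beta})=\ell(\Ad(u_1)e_{-\beta})=\pm y\,\la\alpha,\beta^\vee\ra\quad\text{in }K.$$
The integer $\la\alpha,\beta^\vee\ra$ is $\pm1$, unless $\alpha$ is long and $\beta$ is short, when up to sign it is the ratio of their squared lengths. So we have a contradiction, except when $\alpha$ is long and this ratio equals $\mathrm{char}\,K$.

In that case $\Aut(H)=H$, and we apply the special isogeny from $H$ to the adjoint group of the dual type. It is bijective on points, respects $T$, $B$ and the root subgroups, and interchanges long and short roots. This reduces us to the case where $\alpha$ is short.
\end{proof}

\begin{corollary}\label{cor:key}
\begin{enumerate}
\item[(a)] The weight of a non-zero $B$-semi-invariant regular function on $\cC$ is orthogonal to $J(c)$.
\item[(b)] If $z$ lies in the Zariski closure of $\la c\ra$, then $D(z)\subset D(c)$.
\end{enumerate}
\end{corollary}

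\begin{proof}
Let $\alpha\in J(c)$. A function as in (a) is non-zero at some point $nu$, and this point is fixed by $\alpha^\vee(K^\times)$. For (b), a generic conjugate of $z$ is $U$-conjugate to an element centralizing $\alpha^\vee(K^\times)$. By the Bruhat decomposition of this centralizer, it lies in a cell $Bw'B$ with $w'\alpha=\alpha$.
\end{proof}

\subsection{Two sources of identities}
For $\Lambda\le\Aut(H)$, a \emph{$\Lambda$-identity} is a non-trivial element of $\Lambda*\la x\ra$ that vanishes for all $x\in H$. Pairs of classes like those in the next lemma are studied in \cite{GMT}.

\begin{lemma}\label{lem:pair}
If $c,c'\in\Lambda$ are non-trivial and $D(c)\cap D(c')=\emptyset$, then there is a $\Lambda$-identity.
\end{lemma}

\begin{proof}
Let $\cC,\cC'$ be the two classes. The subgroup $F=\la c,x^{-1}c'x\ra$ of $\Lambda*\la x\ra$ is a free product of two cyclic groups.

\emph{Case 1: $c$ and $c'$ are not both involutions.}
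We claim that every $H$-invariant regular function on $\cC\times\cC'$ is constant. Write such a function as $\sum f_i\otimes f_i'$ with the least possible number of terms. The spans of the $f_i$ and of the $f_i'$ are dual $H$-modules. If they are trivial, the function is constant. Otherwise let $\lambda\ne0$ be a weight of maximal height in the first module. Then $\iota\lambda$ is a weight of maximal height in the second, and the corresponding weight vectors are $B$-semi-invariant. By Corollary \ref{cor:key}(a) and Lemma \ref{lem:cell}(b), $\lambda$ is orthogonal to $J(c)\cup J(c')=\Pi$. This contradiction proves the claim.

Fix a faithful representation of $\Aut(H)$. By the claim, the characteristic polynomial of any given word in a pair from $\cC\times\cC'$ does not depend on the pair. Every automorphism of $H$ normalizes a Borel subgroup \cite[7.2]{St}, so some pair lies in the normalizer of $B$. Let $R\le F$ consist of the words whose value at this pair is in $U$. Then $F/R$ is virtually abelian, so $R$ contains a non-abelian free group. For every $x\in H$ the image of $R$ consists of unipotent matrices. By Kolchin's theorem it is solvable, of derived length bounded independently of $x$. Any non-trivial element deep enough in the derived series of $R$ is a $\Lambda$-identity.

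\emph{Case 2: both are involutions.}
We show that $y=cc''$ has finite order for every $c''\in\cC'$. The same then holds over any algebraically closed extension of $K$. Taking $c''$ generic, we get an identity $(cx^{-1}c'x)^N$.

No non-trivial torus is inverted by both $c$ and an element of $\cC'$. Indeed, both would map the parabolic subgroup of a non-trivial cocharacter of that torus to its opposite, against Lemma \ref{lem:cell}(c).

Suppose that $y$ has infinite order. The Zariski closure of $\la y\ra$ is inverted by $c$ and $c''$, so it contains no non-trivial torus. Hence $\mathrm{char}\,K=0$ and $y=f\exp Y$, where $f$ has finite order and $Y\ne0$ is nilpotent and negated by $c$ and $c''$. Replace $c''$ by its conjugate $c''\exp(-Y)=\exp(Y/2)c''\exp(-Y/2)$. Now $\la c,c''\ra$ is finite. The subspace $\mathfrak p\subset\fh$ negated by both generators contains $Y$. The Killing form is non-degenerate on $\mathfrak p$, since $\mathfrak p$ is the isotypic component of a character of order two. So $\mathfrak p$ contains a non-nilpotent element, and therefore also its semisimple part $Z\ne0$. The smallest torus whose Lie algebra contains $Z$ is inverted by $c$ and $c''$, a contradiction.
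\end{proof}

\begin{lemma}\label{lem:triality}
Let $H$ be of type $D_4$, and let $\sigma,c\in\Lambda$ have $D(\sigma)=\{1,3,4\}$ and $D(c)=\{1,2\}$. Then there is a $\Lambda$-identity.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:PV}(b), $c\in H$ and $\sigma\in H\tau$ for a pinned automorphism $\tau$ of order $3$. The positive roots orthogonal to $\alpha_2$ are $\beta_i=\alpha_1+\alpha_2+\alpha_3+\alpha_4-\alpha_i$, for $i=1,3,4$. They give three commuting copies $L_1,L_3,L_4$ of $\SL_2$, which $\tau$ permutes cyclically.

\emph{The element $\sigma$ is $H$-conjugate to $\tau$.}
By Corollary \ref{cor:key}(b) and Theorem \ref{thm:PV}(c), $\sigma^3=1$. By Lemma \ref{lem:key} we may assume that $\sigma$ centralizes $\alpha_2^\vee(K^\times)$ and acts trivially on $\fh_{\alpha_2}$. The same is true of $\tau$. The centralizer of $\alpha_2^\vee(K^\times)$ in $H$ is $TL_1L_3L_4$. The kernel of $\alpha_2$ on $T$ is a connected torus of dimension three, so it lies in $L_1L_3L_4$. Hence $\sigma\in L_1L_3L_4\tau$. Conjugating by $L_1L_3L_4$, we get $\sigma=y\tau$ with $y\in L_1$. Now $y\,\tau(y)\,\tau^2(y)=\sigma^3=1$. So $y$ is central in $L_1$, say $y=\beta_1^\vee(\epsilon)$ with $\epsilon=\pm1$. Applying $\alpha_1$ to the last equation gives $\epsilon=1$.

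\emph{The element $c$ is a product of two reflections.}
Realize $H$ as the adjoint quotient of $\SO(\OO)$, where $\OO$ is the $8$-dimensional module of node $1$, with the usual weight basis $v_{\pm1},\dots,v_{\pm4}$. Lift $c$ to $\SO(\OO)$. Apply Lemma \ref{lem:key} to $\alpha_3$ and $\alpha_4$. A generic conjugate of $c$ is $U$-conjugate to an element that preserves the lines of $v_{\pm3},v_{\pm4}$ and is trivial on $\fh_{\alpha_3}$ and $\fh_{\alpha_4}$. Such an element is $\pm1$ on the span of these four vectors, and this span is orthogonal to the $B$-invariant plane $\la v_1,v_2\ra$.

After changing the sign of the lift, the fixed space $E$ of $c$ therefore satisfies $\dim(E\cap W^\perp)\ge4$ for a dense set of totally singular planes $W$. As $\dim E^\perp\le4$, a generic $W$ meets $E^\perp$ trivially. Thus $\dim E\ge6$. Since $1\in D(c)$, there is a singular vector $v$ not orthogonal to $cv$. Then $a=cv-v$ is non-singular and orthogonal to $E$. If $r_a$ is the reflection in $a$, then $r_ac$ fixes $E$ and $v$. So $r_ac$ is a reflection $r_b$.

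\emph{The identity.}
The space $\OO$ carries the structure of a split octonion algebra whose automorphism group $G_2$ is the centralizer of $\tau$. All quaternion subalgebras are conjugate under $G_2$, and a generic pair of octonions lies in one of them; see \cite{SV}. The fixed space of $\la U_{\pm\alpha_2}\ra\le G_2$ is $Q=\la v_{\pm1},v_{\pm4}\ra$. It is a non-degenerate subalgebra of dimension four, hence a quaternion subalgebra.

For non-singular $a,b\in Q$, the element $e=r_ar_b$ lies in the image $L_3L_4$ of $\SO(Q)$. Its conjugates by $\tau$ and $\tau^2$ lie in the other two products of two factors. Hence
$$[[e,\tau e\tau^{-1}],\tau^2e\tau^{-2}]=1.$$
This equation is invariant under $G_2$, so by density it holds for all products $e$ of two reflections. Consequently it holds with $\sigma$ in place of $\tau$ and $e=x^{-1}cx$, for every $x\in H$. The resulting word is non-trivial, because the three $\la\sigma\ra$-conjugates of $x^{-1}cx$ generate a free product in $\Lambda*\la x\ra$.
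\end{proof}

\begin{proposition}\label{prop:helly}
If there is no $\Lambda$-identity, then the sets $D(c)$, $1\ne c\in\Lambda$, have a common node.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:pair} any two of them intersect. If one of them is a single $\iota$-orbit, it is therefore contained in all the others. Assume that this does not happen. Outside type $D_4$, Theorem \ref{thm:PV}(a) gives a common node, since $b$ is an $\iota$-orbit. In type $D_4$ the node $2$ is common unless the diagram $\{1,3,4\}$ occurs. If it does, Lemma \ref{lem:triality} excludes the diagrams with two nodes, and the node $1$ is common.
\end{proof}

\subsection{Necessary conditions}\label{ss:necc}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
A finite normal subgroup containing $c\ne1$ would give a mixed identity $[x^N,c]$. Commuting normal subgroups containing $c\ne1$ and $c'\ne1$ would give $[x^{-1}cx,c']$. So Lemma \ref{lem:lin} applies. Write $G=H_1\times\dots\times H_m$. Let $\Gamma_1$ be the normalizer of $H_1$ in $\Gamma$, and let $\pi:\Gamma_1G\to\Aut(H_1)$ be the natural map.

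We claim that no non-trivial $w\in\Gamma_1*\la x\ra$ satisfies $\pi(w(x))=1$ for all $x\in G$. Suppose that $w$ does. Choose $\gamma_i\in\Gamma$ carrying $H_1$ to $H_i$, and put $w_i=\gamma_i[w(x_i),y_i]\gamma_i^{-1}$, with separate variables $x_i,y_i$. On $G$, the word $w_i$ takes values in $G$ with trivial $H_i$-component. So $[\cdots[w_1,w_2],\dots,w_m]$ vanishes on $G$. It is non-trivial by the normal form in an amalgam over $\Gamma$. Raising each variable to the power $[\Gamma:\Gamma^\circ]$ gives a mixed identity of $\Gamma$, which proves the claim.

Thus $\pi$ is injective on $\Gamma_1$, and there is no $\pi(\Gamma_1)$-identity. By Proposition \ref{prop:helly}, some simple root of $H_1$ lies in $D(c)$ for all $1\ne c\in\Gamma_1$. By Lemma \ref{lem:cell}(a), it also lies in $D(c)$ for $c\notin\Gamma_1$. Hence $D_\Gamma\ne\emptyset$.
\end{proof}

\section{Countable groups}\label{sec:count}

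\begin{theorem}\label{thm:count}
A countable non-torsion group that satisfies the linear conditions for high transitivity is highly transitive.
\end{theorem}

\subsection{Some preliminaries about representations}\label{ss:rep}
Let $\Gamma$ be as in Definition \ref{def:lin}, of any cardinality. Let $I\subset\Pi$ be non-empty and invariant under $\iota$ and $\Gamma$. Let $\lambda$ be a positive multiple, lying in the root lattice, of the sum of the fundamental weights in $I$. The irreducible module $V=V_I$ of highest weight $\lambda$ is defined over the prime field. It extends to $\Gamma G$, with pinned automorphisms fixing a highest weight vector $v^+$.

Since $\iota\lambda=\lambda$, the module $V$ has a non-degenerate $G$-invariant form $\la\cdot,\cdot\ra$, symmetric or alternating. Pinned automorphisms fix the standard representative of $w_0$, and so they fix a lowest weight vector $v^-$. Hence they preserve the form as well.

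Let $X\subset\mathbb P(V)$ be the $G$-orbit of the line of $v^+$. It is closed and irreducible, and it spans $V$. We use the same letter for a point of $X$ and for a vector representing it. Points of $X$ correspond to parabolic subgroups of type $I$, and $\la x,y\ra\ne0$ exactly when the two subgroups are opposite. Put
$$\cR=\{c\in\Gamma G:\ \la x,cx\ra\ne0\text{ for some }x\in X\}.$$
This set is open, defined over the prime field, and invariant under conjugation and inversion. It does not contain $1$. By Lemma \ref{lem:cell}(c),
\begin{equation}\label{eq:R}
I\subset D_\Gamma\quad\Longrightarrow\quad\Gamma\setminus\{1\}\subset\cR .
\end{equation}

\subsection{Finding a proximal element}
Over a field with an absolute value, a matrix is \emph{proximal} if it has a simple eigenvalue larger in absolute value than all the others. The calculations with Cartan projections below are in the style of Benoist \cite{Be}.

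\begin{proposition}\label{prop:prox}
Let $\Gamma$ be as in Theorem \ref{thm:count}. We may choose $K$, an absolute value on $K$, and a non-empty set $I\subset D_\Gamma$ invariant under $\iota$ and $\Gamma$, so that some $g\in\Gamma^\circ$ is proximal on $V_I$.
\end{proposition}

\begin{proof}
Choose a finitely generated $\Gamma_0\le\Gamma$ whose Zariski closure has the largest possible dimension. This dimension is positive, and the identity component of the closure is normalized by $\Gamma$. So $\Gamma_0^\circ=\Gamma_0\cap G$ is dense in $G$. Enlarge $\Gamma_0$ so that $\Gamma_0G=\Gamma G$, and so that for each $\alpha\notin D_\Gamma$ it contains some $c\ne1$ with $\alpha\in J(c)$.

The group $\Gamma_0$ is defined over a finitely generated field $K_0$. Only finitely many roots of unity have bounded degree over $K_0$, and the characteristic polynomial of $\Ad$ is not constant on $G$. So some element of $\Gamma_0^\circ$ has an eigenvalue $z$ that is not a root of unity. Adjoin $z$ to $K_0$, and embed $K_0$ in a local field $k$ with $|z|\ne1$ \cite[Lemma 4.1]{Ti}. We may take $K$ countable, so the absolute value of $K_0$ extends to $K$. In the archimedean case we then enlarge $K$ to $\C$.

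Every $\gamma\in G(k)$ has a Cartan decomposition $\gamma=pap'$. Here $p,p'$ lie in a fixed compact subgroup, and $a\in T(k)$ has $|\alpha(a)|\ge1$ for all $\alpha\in\Pi$. Define $\mu(\gamma)$ by $\la\alpha,\mu(\gamma)\ra=\log|\alpha(a)|$. Multiplying $\gamma$ on either side by elements of a compact set changes $\mu(\gamma)$ by a bounded amount. Let
$$\Theta=\{\alpha\in\Pi:\ \la\alpha,\mu(\cdot)\ra\text{ is unbounded on }\Gamma_0^\circ\}.$$
This set is non-empty, and invariant under $\iota$ and $\Gamma$. We prove two facts about it.

(i) \emph{There is one sequence in $\Gamma_0^\circ$ along which $\la\alpha,\mu\ra\to\infty$ for all $\alpha\in\Theta$.}
Take two sequences $\gamma_j=p_ja_jp_j'$ and $\tilde\gamma_j=q_j\tilde a_jq_j'$, and pass to subsequences with $p_j'\to p'$ and $q_j\to q$. Choose $x\in\Gamma_0^\circ$ with $p'xq$ in the open cell $U^-TU$. For large $j$ we have $p_j'xq_j=u_j^-t_ju_j$ with bounded factors. The elements $a_ju_j^-a_j^{-1}$ and $\tilde a_j^{-1}u_j\tilde a_j$ are bounded. So $\mu(\gamma_jx\tilde\gamma_j)=\mu(\gamma_j)+\mu(\tilde\gamma_j)+O(1)$, and (i) follows by induction.

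(ii) \emph{Let $c\in\Gamma_0$ and $\alpha\in\Theta\cap J(c)$. If $\beta\in D(c)$ is adjacent to the connected component of $J(c)$ containing $\alpha$, then $\beta\in\Theta$.}
Put $w=w_c$. Take $\gamma_j=p_ja_jp_j'$ with $p_j\to p$ and $\la\alpha,\nu_j\ra\to\infty$, where $\nu_j=\mu(\gamma_j)$. Choose $x\in\Gamma_0^\circ$ with $p^{-1}x^{-1}cxp\in BwB$. For large $j$ we have $p_j^{-1}x^{-1}cxp_j=u_j\dot wb_j$, with $u_j\in U(k)$ and $b_j\in B(k)$ bounded. Conjugation by $a_j^{-1}$ keeps $u_j$ and $b_j$ bounded. Therefore
$$\mu(c^{-1}\gamma_j^{-1}x^{-1}cx\gamma_j)=\nu_j-w^{-1}\nu_j+O(1).$$
Here we used that $\nu_j-w^{-1}\nu_j$ is dominant. Its pairing with $J(c)$ is zero, and for $\beta\in D(c)$ its pairing with $\beta$ is $\la\beta,\nu_j\ra+\la-w\beta,\nu_j\ra$, where $-w\beta$ is a positive root.

For $\alpha'\in J(c)$ we have $\la-w\beta,\alpha'^\vee\ra=-\la\beta,\alpha'^\vee\ra\ge0$, with strict inequality if $\alpha'$ is adjacent to $\beta$. So the support of $-w\beta$ contains the neighbors of $\beta$ in $J(c)$. It also contains every node of $J(c)$ adjacent to it, since otherwise that pairing would be negative. Hence it contains $\alpha$, and $\la-w\beta,\nu_j\ra\to\infty$. This proves (ii).

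Both $\Theta$ and $D_\Gamma$ meet every component of the Dynkin diagram. Choose $\alpha\in\Theta$ as close as possible to $D_\Gamma$. If $\alpha\notin D_\Gamma$, take $1\ne c\in\Gamma_0$ with $\alpha\in J(c)$. A shortest path from $\alpha$ to $D_\Gamma\subset D(c)$ has a first node in $D(c)$. By (ii) this node is in $\Theta$, contrary to the choice of $\alpha$. Thus $I=\Theta\cap D_\Gamma$ is non-empty.

Every weight of $V_I$ other than $\lambda$ is at most $\lambda-\alpha$ for some $\alpha\in I$. So, along a subsequence of the sequence in (i), suitable scalar multiples of $\gamma_j$ converge to an operator $R$ of rank one. By irreducibility there is $x\in\Gamma_0^\circ$ with $\mathrm{tr}(Rx)\ne0$. Then $g=\gamma_jx$ is proximal for large $j$.
\end{proof}

\subsection{Step 1: transversality to a thin subgroup}\label{ss:step1}
Fix $V$, $X$ and $g$ as above. Give $V$ a Hermitian norm if $K=\C$, and a maximum norm otherwise. Points of $X$ will be represented by unit vectors. Let $z$ be the dominant eigenvalue of $g$. Since $g$ preserves the form, it has eigenvectors $\xi,\eta$ for $z,z^{-1}$ such that
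\begin{equation}\label{eq:g}
z^{-N}g^N\to\frac{\la\eta,\cdot\ra}{\la\eta,\xi\ra}\,\xi,\qquad
z^{-N}g^{-N}\to\frac{\la\xi,\cdot\ra}{\la\xi,\eta\ra}\,\eta .
\end{equation}
Both lie in $X$, because $X$ is closed and spans $V$.

For $d\in\GL(V)$ let $\delta(d)=\|\wedge^2d\|/\|d\|^2\in(0,1]$ be the ratio of the first two singular values. There are a vector $u_d$ and a functional $\phi_d$ with
\begin{equation}\label{eq:svd}
\|u_d\|=\|d\|,\qquad\|\phi_d\|=1,\qquad\|d-u_d\otimes\phi_d\|\le\delta(d)\|d\|.
\end{equation}

\begin{lemma}\label{lem:dense}
Let $O\subset X$ be open in the metric topology and meet $\Gamma^\circ\xi$. Then $O\cap\Gamma^\circ\zeta$ is Zariski dense in $X$ for every $\zeta\in X$.
\end{lemma}

\begin{proof}
We may assume that $\xi\in O$. Given a proper Zariski closed $Z\subset X$, choose $\zeta'\in\Gamma^\circ\zeta\setminus Z$ with $\la\eta,\zeta'\ra\ne0$. Then $g^N\zeta'\in O$ for all $N\ge N_0$. The Zariski closure of $\{g^N:N\ge N_0\}$ is a closed subsemigroup, so it contains $1$. Hence these points do not all lie in $Z$.
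\end{proof}

The next lemma is an elementary counterpart of Guivarc'h's theorem on the regularity of stationary measures \cite{Gu}.

\begin{lemma}\label{lem:escape}
There are $s\in(0,1]$ and $\epsilon_0>0$ with the following property. Given finitely many unit functionals $\phi_i$ and numbers $r_i>0$ with $\sum r_i^s<\epsilon_0$, there is $x\in\Gamma^\circ\xi$ with $|\phi_i(x)|>r_i$ for all $i$.
\end{lemma}

\begin{proof}
Let $n=\dim V$. By Zariski density there are points $x_i=\gamma_i\xi$, $1\le i\le2n$, with $\gamma_i\in\Gamma^\circ$ and $\la\eta,x_i\ra\ne0$, any $n$ of which are linearly independent. Choose $\epsilon\in(0,1)$ so small that
\begin{itemize}
\item every unit functional $\phi$ has $|\phi(x_i)|\ge2\epsilon$ for at least $n$ indices $i$;
\item $\la\eta,\cdot\ra$ is bounded away from zero on the balls $O_i\subset V$ of radius $\epsilon$ about the $x_i$.
\end{itemize}
By \eqref{eq:g} we can fix $N$ such that $h_i=\gamma_ig^N$ maps each vector in $\bigcup_jO_j$ to a multiple of a vector in $O_i$. Let $L\ge2$ bound all the numbers $\|h_i\|\|h_i^{-1}\|$, and define $s$ by $L^s=2$.

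Choose $i_1,\dots,i_l$ independently and uniformly at random, and let $x$ be a unit multiple of $h_{i_1}\cdots h_{i_l}x_1$. Fix a unit functional $\phi$ and $1\le j\le l$, and put $h=h_{i_1}\cdots h_{i_{j-1}}$. Then $x$ is proportional to $hv$ for some $v\in O_{i_j}$. Conditionally on $i_1,\dots,i_{j-1}$, the event $|\phi(hx_{i_j})|\ge2\epsilon\|\phi\circ h\|$ has probability at least $1/2$. On this event
$$|\phi(x)|=\frac{|\phi(hv)|}{\|hv\|}\ge\frac{\epsilon\|\phi\circ h\|}{2\|h\|}\ge\epsilon L^{-j}.$$
So $|\phi(x)|<\epsilon L^{-j}$ has probability at most $2^{-j}$. It follows that, for $0<r<\epsilon$ and $l$ large in terms of $r$, the event $|\phi(x)|\le r$ has probability at most $2(r/\epsilon)^s$. A union bound proves the lemma with $\epsilon_0=\epsilon^s/2$.
\end{proof}

\begin{definition}
A subgroup $\Delta\le\Gamma$ is \emph{thin} if it is finitely generated and $\sum_{d\in\Delta}\delta(d)^s<\infty$, where $s$ is as in Lemma \ref{lem:escape}.
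\end{definition}

\begin{lemma}\label{lem:trans}
Let $\Delta$ be thin and $A\subset\Gamma$ finite. There are an open set $O\subset X$ meeting $\Gamma^\circ\xi$, a finite set $\Delta'\subset\Delta$ and $\omega>0$ such that
$$|\la y,dx\ra|\ge\omega\|d\|\qquad\text{for all }x,y\in AO\text{ and }d\in\Delta\setminus\Delta'.$$
\end{lemma}

\begin{proof}
For a unit vector $x$ put $F_d(x)=\|dx\|/\|d\|$. We first find $O$ such that $F_d$ is bounded below on $AO$, uniformly in $d\in\Delta$. Fix a finite symmetric generating set $S$ of $\Delta$. By \eqref{eq:svd} there is $C=C(S)$ such that
\begin{equation}\label{eq:slow}
\big|F_{ed}(x)-|\phi_d(x)|\big|\le C\delta(d)\qquad(e\in S\cup\{1\}).
\end{equation}
Indeed $ed$ differs from $eu_d\otimes\phi_d$ by at most $\|e\|\|e^{-1}\|\delta(d)\|ed\|$. Estimates of this kind are familiar from \cite{BPS}.

Give each $d\ne1$ a parent in $Sd$ of smaller word length. For $p\in\Delta$ let $r(p)$ be the sum of $\delta(d)$ over $p$ and all its descendants $d$. Summing \eqref{eq:slow} along the path from $p$ to such a $d$ gives
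$$F_d(x)\ge|\phi_p(x)|-3Cr(p).$$
Distinct elements of the same word length $l$ have disjoint sets of descendants. Since $s\le1$,
$$\sum_{|p|=l}r(p)^s\le\sum_{|d|\ge l}\delta(d)^s\longrightarrow0\qquad(l\to\infty).$$
For large $l$ we may thus apply Lemma \ref{lem:escape} to the normalized functionals $\phi_p\circ a$, where $|p|=l$ and $a\in A$, with radii a fixed multiple of $r(p)$. We get $x_0\in\Gamma^\circ\xi$ such that $|\phi_p(x)|>4Cr(p)$ for all $|p|=l$ and $x\in Ax_0$. These finitely many inequalities persist on $AO$ for some neighborhood $O$ of $x_0$. There $F_d\ge C\min_{|p|=l}r(p)$ whenever $|d|\ge l$. Each of the finitely many other $F_d$ is bounded below trivially.

Now let $x,y\in AO$ and $\psi=\la y,\cdot\ra$. Since $d^{-1}$ is the adjoint of $d$, the ratio $\|\psi\circ d\|/\|d\|$ is comparable to $F_{d^{-1}}(y)$. So both $\|dx\|/\|d\|$ and $\|\psi\circ d\|/\|d\|$ are bounded below. By \eqref{eq:svd}, so are $|\phi_d(x)|$ and $|\psi(u_d)|/\|d\|$, once $\delta(d)$ is small enough. Finally $\psi(dx)=\psi(u_d)\phi_d(x)+O(\delta(d)\|d\|)$. The lemma follows, because $\delta(d)$ exceeds any given positive number for only finitely many $d\in\Delta$.
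\end{proof}

\subsection{Step 2: enlarging a thin subgroup}\label{ss:step2}

\begin{proof}[Proof of Theorem \ref{thm:count}]
We verify condition (E) of Proposition \ref{prop:ext} for the family of thin subgroups. Let $\Delta$, $E$, $(a_i)$ and $(b_i)$ be given. Apply Lemma \ref{lem:trans} with $A=\{a_i^{-1},b_i^{-1}:1\le i\le m\}$.

Since the tuples are separated, $b_idb_j^{-1}\ne1$ and $a_ida_j^{-1}\ne1$ for $d\in\Delta$, unless $i=j$ and $d=1$. By \eqref{eq:R} and Lemma \ref{lem:dense}, we can choose $\xi'=\gamma\xi$ and $\eta'=\gamma'\eta$ in $O$, with $\gamma,\gamma'\in\Gamma^\circ$, such that for all $d\in\Delta'$ and all $i,j$ the numbers
$$\la\xi',b_idb_j^{-1}\xi'\ra,\qquad\la\eta',a_ida_j^{-1}\eta'\ra,\qquad\la\eta',a_idb_j^{-1}\xi'\ra,\qquad\la\xi',b_ida_j^{-1}\eta'\ra$$
are non-zero, apart from the first two when $i=j$ and $d=1$.

Attach the point $x_{\tau_i}=b_i^{-1}\xi'$ to the letter $\tau_i$, and the point $x_{\tau_i^{-1}}=a_i^{-1}\eta'$ to its inverse. After decreasing $\omega$, we have for all letters $\sigma,\sigma'$ and all $d\in\Delta$
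\begin{equation}\label{eq:trans}
|\la x_{\sigma^{-1}},dx_{\sigma'}\ra|\ge\omega\|d\|,\qquad\text{unless }d=1\text{ and }\sigma'=\sigma^{-1}.
\end{equation}

Put $t=\gamma g^N\gamma'^{-1}$ and $\tau_i=b_i^{-1}ta_i$. The function $\delta$ is insensitive to scalars. By \eqref{eq:g} we may rescale the matrix of each letter $\sigma$ so that
$$\|\sigma-x_\sigma\otimes\la x_{\sigma^{-1}},\cdot\ra\|\le\epsilon_N,\qquad\text{where }\epsilon_N\to0.$$
Below, $C$ denotes constants that depend neither on $N$ nor on the word considered. In particular $\|\sigma\|\le C$ and $\|\wedge^2\sigma\|\le C\epsilon_N$.

Fix $\epsilon_1\le1/2$ such that $|\la x,v\ra|\le\omega/2$ whenever $\|x\|=1$ and $\|v\|\le\epsilon_1$. Take $N$ so large that $4\epsilon_N/\omega\le\epsilon_1$. If \eqref{eq:trans} applies to $(\sigma,d,\sigma')$ and $\|v-x_{\sigma'}\|\le\epsilon_1$, then
$$\sigma dv=\beta v',\qquad|\beta|\ge\frac\omega2\|d\|,\qquad\|v'-x_\sigma\|\le\epsilon_1,$$
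where $\beta=\la x_{\sigma^{-1}},dv\ra$.

Let $W$ be a reduced word \eqref{eq:word}. Apply this estimate $k+1$ times to compute $\sigma_1Wx_{\sigma_k}$. We obtain $\|W\|\ge C^{-(k+1)}\prod_j\|d_j\|$. On the other hand $\|\wedge^2W\|\le(C\epsilon_N)^k\prod_j\delta(d_j)\|d_j\|^2$. Therefore
\begin{equation}\label{eq:gap}
\delta(W)\le(C\epsilon_N)^k\prod_{j=0}^k\delta(d_j).
\end{equation}
With $P=\sum_{d\in\Delta}\delta(d)^s$, the sum of $\delta(W)^s$ over all reduced words is at most
$$\sum_{k\ge1}(2m)^k(C\epsilon_N)^{sk}P^{k+1}.$$
This is finite for large $N$, so $\la\Delta,\tau_1,\dots,\tau_m\ra$ is thin. For large $N$, \eqref{eq:gap} also gives $\delta(W)<\delta(e)$ for every reduced word $W$ and every $e$ in the finite set $E$. So no reduced word takes a value in $E$.
\end{proof}

\section{Uncountable groups}\label{sec:uncount}

In this section $\Gamma$ is uncountable and satisfies the linear conditions for primitivity. A subfield of $K$ is \emph{small} if its cardinality is less than $|\Gamma|$. Every small subset of $\Gamma$ is defined over a small algebraically closed subfield. A point $t\in G$ is \emph{generic over $L$} if it lies in no proper closed subset defined over $L$.

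\subsection{Generic elements}
The first lemma uses the stabilizer argument of the model theory of groups.

\begin{lemma}\label{lem:generic}
Let $1\ne N\lhd\Gamma$. Then $N\cap G$ contains a generic point over every small subfield.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lin}, the centralizer of $N$ in $\Aut(G)$ is trivial. By the noetherian property, so is the centralizer of a finite subset $\{c_1,\dots,c_r\}\subset N$. The map $\gamma\mapsto(\gamma c_i\gamma^{-1})_i$ is then injective on $\Gamma$, so $|N\cap G|=|\Gamma|$.

For a small algebraically closed field $L$, let $e(L)$ be the largest transcendence degree of $L(t)$ over $L$, for $t\in N\cap G$. It is positive, and it does not increase when $L$ is enlarged. Let $e$ be its least value. We must show that $e=\dim G$. Choose $L$ with $e(L)=e$, large enough that the elements of $\Gamma$ defined over $L$ are Zariski dense in $\Gamma$.

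Take $t,t'\in N\cap G$ of transcendence degree $e$ over $L$ and over $\overline{L(t)}$, respectively. Their loci $Y,Y'$ over $L$ are irreducible of dimension $e$, and $(t,t')$ is generic in $Y\times Y'$. Let $\gamma\in\Gamma$ be defined over $L$. Then $t\gamma t'\gamma^{-1}\in N\cap G$ is a generic point of the closure of $Y\gamma Y'\gamma^{-1}$. So this irreducible set has dimension at most $e$. It therefore equals both $Y\gamma y'\gamma^{-1}$ and $y\gamma Y'\gamma^{-1}$, for any $y\in Y$ and $y'\in Y'$. Thus
$$y^{-1}Y=\gamma\,(Y'y'^{-1})\,\gamma^{-1}.$$
It follows that $Z=y^{-1}Y$ is independent of $y$, so it is a closed connected subgroup. It also follows that $Z$ is normalized by all these $\gamma$, hence by $\Gamma$. Since $\dim Z=e>0$, we get $Z=G$.
\end{proof}

Let $I$, $V$, $X$ and $\cR$ be as in \S\ref{ss:rep}. The next lemma is a variant of Tomanov's argument \cite{To}.

\begin{lemma}\label{lem:tom}
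Let $w(x)=c_0x^{\epsilon_1}c_1\cdots x^{\epsilon_k}c_k$, with $k\ge1$, $\epsilon_j=\pm1$ and $c_j\in\Gamma$. Assume that $c_j\in\cR$ whenever $\epsilon_j\ne\epsilon_{j+1}$. If $t\in G$ is generic over an algebraically closed field over which the $c_j$ are defined, then $w(t)\in\cR$.
\end{lemma}

\begin{proof}
It suffices to find one $t\in G$ with $w(t)\in\cR$. Let $\nu$ be a regular dominant cocharacter, and put $q=\la\lambda,\nu\ra$. Take $t=y\nu(z)y'^{-1}$, with $y,y'\in G$ and $z\in K^\times$, and put $\xi=yv^+$ and $\eta=y'v^-$. On $V$, both $t$ and $t^{-1}$ are Laurent polynomials in $z$ of top degree $q$. Their leading coefficients are non-zero multiples of $\xi\otimes\la\eta,\cdot\ra$ and $\eta\otimes\la\xi,\cdot\ra$.

For $v\in X$, the coefficient of $z^{kq}$ in $\la v,w(t)v\ra$ is therefore a non-zero constant times a product of pairings. Each pairing either involves two distinct members of $\{v,\xi,\eta\}$, or is $\la\xi,c_j\xi\ra$ or $\la\eta,c_j\eta\ra$ with $\epsilon_j\ne\epsilon_{j+1}$. None of them vanishes identically on the irreducible variety $X^3$. So $\la v,w(t)v\ra\ne0$ for suitable $v,y,y',z$.
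\end{proof}

\subsection{Sufficient conditions}

\begin{theorem}\label{thm:uncount}
An uncountable group $\Gamma$ that satisfies the linear conditions for primitivity is primitive. If it satisfies the linear conditions for high transitivity, it is highly transitive.
\end{theorem}

\begin{proof}
For the second claim take $I=D_\Gamma$. We verify (E). Choose $t\in\Gamma^\circ$ generic over a field of definition of $\Delta$, $E$ and the two tuples. Expand a reduced word $W$ in terms of $t$. The constants at the changes of sign have the form $b_idb_j^{-1}$ or $a_ida_j^{-1}$. They are non-trivial, so they lie in $\cR$ by \eqref{eq:R}. By Lemma \ref{lem:tom}, $We^{-1}\in\cR$ for every $e\in E$. In particular $W\ne e$.

For the first claim take $I=\Pi$. Fix $f\in\Gamma^\circ\cap\cR$, which exists by density. Call a subgroup $\Delta\le\Gamma$ \emph{good} if
$$(\Delta\setminus\{1\})\cup\Delta f\subset\cR.$$
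The trivial subgroup is good, and so is the union of a chain of good subgroups. A good subgroup does not contain $f$. Let $\Delta$ be small and good, and let $\gamma\in\Gamma$ and $1\ne N\lhd\Gamma$. We enlarge $\Delta$ in two ways, each time using an element $t$ generic over a field of definition of $\Delta$, $f$ and $\gamma$.

\emph{Meeting the coset $\gamma N$.} Take $t\in N\cap G$ and adjoin $\gamma t$. In a reduced word $W$, the constants at the changes of sign are $d$ or $\gamma^{-1}d\gamma$, with $1\ne d\in\Delta$. They lie in $\cR$. By Lemma \ref{lem:tom}, $W$ and $Wf$ are in $\cR$. So $\la\Delta,\gamma t\ra$ is good.

\emph{Generating $\gamma$ with the help of $f$.} Take $t\in\Gamma^\circ$ and adjoin both $t$ and $ft\gamma tf^{-1}$. In a reduced word in these two letters, the constants at the changes of sign of $t$ are
$$d\ \text{ or }\ f^{-1}df\quad(1\ne d\in\Delta),\qquad df\ \text{ or }\ f^{-1}d\quad(d\in\Delta).$$
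All of them lie in $\cR$, so the enlarged group is good as before. Together with $f$ it generates a subgroup containing $\gamma$.

Enumerate the pairs $(\gamma,c)$ with $c\ne1$ by the ordinals $j<|\Gamma|$. At each stage perform both enlargements, with $N$ the normal closure of $c$. The group at stage $j$ has cardinality at most $|j|+\aleph_0$, so it is small. The union $\Delta$ is good, hence proper. It is prodense, and $\la\Delta,f\ra=\Gamma$. Now apply \eqref{eq:crit}.
\end{proof}

\section{Torsion groups}\label{sec:torsion}

We use three known results.
\begin{itemize}
\item For each adjoint simple group $H$ there is a representation with the following property. If a finite subgroup $F\le H$ has the same invariant subspaces as $H$, then $[H^\varphi,H^\varphi]\le F\le H^\varphi$ for some Frobenius map $\varphi$, and $[H^\varphi,H^\varphi]$ is a non-abelian simple group \cite[Theorems 0.5 and 0.6]{LP}.
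\item An infinite simple torsion linear group is a group of Lie type over a locally finite field (Belyaev, Borovik, Hartley--Shute \cite{HS}, Thomas \cite{Th}).
\item The maximal $p$-subgroups of a torsion linear group are conjugate \cite[9.10]{We}.
\end{itemize}

\begin{theorem}\label{thm:torsion}
A torsion group that satisfies the linear conditions for primitivity is primitive.
\end{theorem}

\begin{proof}
By Schur's theorem $\Gamma$ is locally finite. Let $\Lambda_i$ be the projection of $\Gamma^\circ$ to the simple factor $H_i$. It is Zariski dense. So in any given representation, every sufficiently large finite subgroup of $\Lambda_i$ spans the same algebra as $H_i$. By the first result, the commutator subgroups of these finite groups are simple. Their directed union $[\Lambda_i,\Lambda_i]$ is therefore an infinite simple group.

The group $[\Gamma^\circ,\Gamma^\circ]$ is a subdirect product of these simple groups, so it is isomorphic to the direct product of some of them. Let $S$ be the product of one $\Gamma$-orbit of its simple factors. Then $S$ is a minimal normal subgroup of $\Gamma$. By Lemma \ref{lem:lin} it is contained in every non-trivial normal subgroup.

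The factors of $S$ are isomorphic groups of Lie type, say in characteristic $p$. Let $P$ be the product of the unipotent radicals of a Borel subgroup in each factor. It is a maximal $p$-subgroup of $S$. Put $\Delta=N_\Gamma(P)$. The Frattini argument gives $\Gamma=\Delta S$, so $\Delta$ is prodense. The group $\Delta\cap S$ is the product of the Borel subgroups. It is proper in $S$, and by the Bruhat decomposition it has finitely many double cosets in $S$. So $\Delta$ is proper, and together with a finite set it generates $\Gamma$. Now apply \eqref{eq:crit}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:prim}]
It is clear that (1) implies (2). Assume (2). Then $\Gamma$ has no non-trivial finite normal subgroup, since it would be transitive on an infinite set. If two non-trivial normal subgroups commute, then $\Gamma$ is of affine or diagonal type by \cite[Proposition A.1]{GG}, which holds for arbitrary groups. Otherwise Lemma \ref{lem:lin} applies. This gives (3).

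Assume (3). In the affine and diagonal cases, $\Delta$ is a maximal subgroup of $\Delta\ltimes M$ with trivial core. Under the linear conditions, use Theorem \ref{thm:torsion} if $\Gamma$ is a torsion group, Theorem \ref{thm:uncount} if it is uncountable, and Theorem \ref{thm:GG} otherwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MS}]
Let $\Gamma$ act on the adjoint semisimple quotient of the identity component of its Zariski closure. The kernel is virtually solvable. Each $\Gamma$-orbit of simple factors gives an infinite quotient of $\Gamma$ satisfying Definition \ref{def:lin}. By Theorem \ref{thm:prim}, the kernel of this quotient is the core of a maximal subgroup of infinite index. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ht}]
Theorem \ref{thm:nec} shows that (2) implies (3). Theorems \ref{thm:count} and \ref{thm:uncount} show that (3) implies (1).

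Assume (1). By Zassenhaus's theorem, the solvable subgroups of $\Gamma$ have bounded derived length. So $\Gamma$ does not contain the finitary alternating group of an infinite set. Nor is $\Gamma$ a torsion group. Otherwise it would be locally finite, every finite symmetric group would be a quotient of a finite subgroup, and there would be finite $2$-subgroups of unbounded derived length.

A closing-off argument places any finite subset of $\Gamma$ in a countable subgroup that acts faithfully and highly transitively on a countably infinite subset. By \cite[Theorem 5.9]{HO}, a countable highly transitive group that does not contain the finitary alternating group has no mixed identity. Hence $\Gamma$ has none.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
Let $\theta$ be the highest root, and let $I$ be the set of simple roots not orthogonal to it. By Theorem \ref{thm:ht} it suffices to show that $I\subset D(c)$ for all $1\ne c\in\Gamma$. In types $A,D,E$ this is Theorem \ref{thm:PV}(c).

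Now let $c$ have infinite order. The Zariski closure of $\la c\ra$ contains either a non-trivial torus or, in characteristic zero, a non-trivial unipotent element. In the first case it contains an element $z$ conjugate to some $t\in T$ with $\theta(t)\ne1$, because the long roots span the root space. Then $z$ has a conjugate in $T(U_{-\theta}\setminus\{1\})$. In the second case let $z$ be the unipotent element. The closure of its class contains the long root elements. In both cases the closure of the class of $z$ meets $Bs_\theta B$, whose elements map the standard parabolic subgroup of type $I$ to an opposite one. This is an open condition, so $I\subset D(z)$. By Corollary \ref{cor:key}(b), $I\subset D(c)$.
\end{proof}

\section{Further questions}

Our results leave open the exact degree of transitivity of a linear group that satisfies both the linear conditions for primitivity and a mixed identity. The simplest arithmetic case is the following.

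\begin{question}
Does $\PSp_4(\Z)$ have a faithful $2$-transitive action?
\end{question}

The group $\PSL_2(\overline{\mathbb F}_p)$ is $3$-transitive on the projective line and is not highly transitive. We do not know whether $3$ is the largest degree for which this can happen.

\begin{question}
Is every infinite linear group with a faithful $4$-transitive action highly transitive?
\end{question}

\end{document}
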